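# Global weak solutions for compressible nematic liquid crystal flow with an arbitrary initial director

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global finite-energy weak solutions of the simplified compressible Ericksen–Leslie system for every initial director in $H^1(\Omega;S^2)$. No smallness, hemisphere or symmetry condition is imposed. In two dimensions the result holds for all $\gamma>1$, in the usual weak formulation. In three dimensions it holds for $\gamma>15/7$, and also for the incompressible system, with the elastic force written as the integrable function $(\nabla d)^\top\Delta d$. The main step shows that concentrating elastic energy exerts no force on a viscous fluid in the limit.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$, $N=2,3$, be a bounded domain of class $C^{2+\nu}$, $\nu>0$. Let $T>0$ be arbitrary and $Q=\Omega\times(0,T)$. We study

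$$\partial_t\rho+\operatorname{div}(\rho u)=0,\tag{1.1}$$

$$\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+a\nabla\rho^\gamma=\mu\Delta u+(\mu+\lambda)\nabla\operatorname{div}u-F,\tag{1.2}$$

$$\partial_td+u\cdot\nabla d=\Delta d+|\nabla d|^2d,\qquad d\in S^2.\tag{1.3}$$

Here $a,\mu>0$ and $\mu+\lambda\ge0$. The two further constants in [JJW1] can be removed by rescaling $t,u,\rho$. On $\partial\Omega$ we impose $u=0$, together with either the homogeneous Neumann condition for $d$, as in [JJW1], or the Dirichlet condition $d=d_0$.

The elastic force is $F=(\nabla d)^\top\Delta d$, that is, $F_i=\partial_id\cdot\Delta d$. Wherever $d\in H^2_{\rm loc}$, it has the divergence form

$$F=\operatorname{div}\mathbb T(d),\qquad \mathbb T(d)=\nabla d\odot\nabla d-\tfrac12|\nabla d|^2I,\tag{1.4}$$

where $(\nabla d\odot\nabla d)_{ij}=\partial_id\cdot\partial_jd$.

### Previous results

- Jiang, Jiang and Wang [JJW1] obtained global weak solutions for $\gamma>N/2$ when $d_0\in H^2$ is uniformly close to a constant unit vector. In three dimensions they obtain only $|d|\le1$.
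- For $N=2$, the same authors [JJW2] treated bounded domains under a restriction on the energy, and the plane under an angle condition on $d_0$. Recent large-data results assume an angle condition and large bulk viscosity [LMX], or a density-dependent bulk viscosity [LeW].
- For $N=3$, Lin, Lai and Wang [LLW] proved existence for $\gamma>3/2$ when $d_0\in H^1$ takes values in a closed hemisphere. To my knowledge this is the best previous large-data result.
- For the incompressible system, arbitrary data are allowed when $N=2$ [LiLW, Ho]. For $N=3$, the known results assume the hemisphere condition [LW, BN] or an axisymmetric ansatz [KW], or they produce measure-valued solutions [La].

### The result

We assume only that the data have finite energy:

$$0\le\rho_0\in L^\gamma,\quad m_0=0\text{ on }\{\rho_0=0\},\quad |m_0|^2/\rho_0\in L^1,\quad d_0\in H^1(\Omega;S^2).\tag{1.5}$$

We write $L^pX$ for $L^p(0,T;X(\Omega))$, and $C_wX$ for weakly continuous functions on $[0,T]$.

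**Definition.** A *finite-energy weak solution* is a triple $(\rho,u,d)$ with the following properties.

1. We have $0\le\rho\in C_wL^\gamma$, $u\in L^2H^1_0$, $\rho u\in C_wL^{2\gamma/(\gamma+1)}$, $d\in C_wH^1$ and $|d|=1$. Also $(\rho,\rho u,d)(0)=(\rho_0,m_0,d_0)$.
2. After extension by zero, $(\rho,u)$ solves (1.1) on $\mathbb R^N\times(0,T)$, in the distributional and renormalized senses.
3. The function $h=\partial_td+u\cdot\nabla d$ belongs to $L^2(Q)$, and
$$\int_Q\nabla d:\nabla\phi=\int_Q(|\nabla d|^2d-h)\cdot\phi .$$
In the Neumann case this holds for all $\phi\in C^\infty(\overline Q)$. In the Dirichlet case it holds for $\phi\in C_c^\infty(Q)$, and $d(t)-d_0\in H^1_0$.
4. Equation (1.2) holds in $\mathcal D'(Q)$ with $F=(\nabla d)^\top\Delta d$.
5. For a.e. $t$, with $\mathcal E_0$ the energy of the data,
$$\int_\Omega\Big(\frac{\rho|u|^2}2+\frac{a\rho^\gamma}{\gamma-1}+\frac{|\nabla d|^2}2\Big)(t)+\int_0^t\!\!\int_\Omega\big(\mu|\nabla u|^2+(\mu+\lambda)|\operatorname{div}u|^2+|h|^2\big)\le\mathcal E_0 .$$

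By property 3, $\Delta d$ is an integrable function, and the pointwise product $F=(\nabla d)^\top\Delta d=(\nabla d)^\top h$ lies in $L^2L^1$. This way of writing the force is used, for example, in [HWW, EL].

**Theorem 1.** *Assume (1.5), and impose either boundary condition on $d$.*

**(a)** *If $N=2$ and $\gamma>1$, there is a finite-energy weak solution. It satisfies $d(t)\in H^2_{\rm loc}(\Omega)$ for a.e. $t$, and (1.4) holds in $\mathcal D'(Q)$.*

**(b)** *If $N=3$ and $\gamma>15/7$, there is a finite-energy weak solution. For a.e. $t$ there is a relatively closed set $\Sigma_t\subset\Omega$ with $\mathcal H^1(\Sigma_t)\le C\mathcal E_0$ such that $d(t)\in H^2_{\rm loc}(\Omega\setminus\Sigma_t)$. In particular (1.4) holds off $\Sigma_t$.*

**(c)** *The conclusions of (b) hold for the three-dimensional incompressible system, for every $u_0\in L^2_\sigma(\Omega)$ and $d_0\in H^1(\Omega;S^2)$. Here $\rho\equiv1$, $\operatorname{div}u=0$, and (1.2) is tested with divergence-free fields.*

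**Scope.** Part (a) removes the geometric and smallness conditions in the full range of $\gamma$, with the momentum equation understood exactly as in [JJW1]. Parts (b) and (c) remove them in three dimensions, and no defect measure appears in the equations.

In three dimensions I do not prove (1.4) across $\Sigma_t$, whereas [LLW, LW] do obtain it for hemisphere data. Identity (1.4) is a stationarity condition, and stationarity can be lost under weak limits even for harmonic maps [DLL]. The range $3/2<\gamma\le15/7$ in three dimensions is not treated. The bound $d\in L^2H^2$ of [JJW1], which comes from their smallness condition, is not claimed in either dimension.

**Method.** We use the Ginzburg–Landau approximation. For $N=2$ we combine the concentration-cancellation idea of [K, DHW] with the observation that the Lions–Feireisl theory tolerates forces in $L^2L^1$.

For $N=3$ the energy may concentrate on curves. A viscous fluid should not sustain a force on a set of zero capacity. However, the curves have no uniform speed bound, and the pressure need not be square integrable. We therefore work near the scale of concentration, using divergence-free test fields with a positivity property. A martingale argument then assembles the local information.

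## 2. The fluid equations and the approximation

We use the Lions–Feireisl compactness theorem [Li, FNP, Fe] in the following form.

**Lemma 2.** *Let $\gamma>N/2$. Let $(\rho_n,u_n)$ be renormalized solutions of (1.1)–(1.2) with forces $F_n$ and data $(\rho_0,m_0)$. Suppose that $\rho_n^\gamma+\rho_n|u_n|^2$ is bounded in $L^\infty L^1$, $u_n$ in $L^2H^1_0$, and $F_n$ in $L^2L^1$.*

*(i) The sequence $\rho_n$ is bounded in $L^{\gamma+\beta}(Q)$ whenever $0<\beta<\min\{2\gamma/N-1,\ \gamma/N\}$.*

*(ii) Suppose $F_n\to F\in L^2L^1$ in $\mathcal D'(Q)$. Then, along a subsequence, $\rho_n\to\rho$ in $L^\gamma(Q)$ and in $C_wL^\gamma$, $u_n\rightharpoonup u$ in $L^2H^1_0$, and $\rho_nu_n\to\rho u$ in $C_wL^{2\gamma/(\gamma+1)}$. The limit is a renormalized solution with force $F$ and the same data.*

*Proof.* The classical proof uses the momentum equation in three places. We check the additional force term in each.

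*Pressure estimate.* The test field is $\psi(t)\mathcal B[\rho_n^\beta-|\Omega|^{-1}\int_\Omega\rho_n^\beta]$, where $\mathcal B$ is the Bogovskii operator. The classical terms are bounded for the stated $\beta$. The field is bounded in $L^\infty W^{1,\gamma/\beta}\subset L^\infty(Q)$, because $\gamma/\beta>N$. So the force term is bounded too. This proves (i).

*Time compactness.* Since $L^1\subset H^{-2}$, the sequence $\partial_t(\rho_nu_n)$ is bounded in $L^2H^{-3}$. This gives the convergence of $\rho_nu_n$, and hence of $\rho_nu_n\otimes u_n$, as usual.

*Effective viscous flux.* The test fields are $\phi\,\nabla\Delta^{-1}[1_\Omega b(\rho_n)]$, with $\phi\in C_c^\infty(Q)$ and $b$ a bounded truncation. By the renormalized equation, a subsequence of $b(\rho_n)$ converges in $C_wL^p$ for all $p<\infty$. The operator $\nabla\Delta^{-1}:L^p(\Omega)\to C(\overline\Omega)$ is compact for $p>N$, so the test fields converge uniformly. Since $F_n\to F$ weakly as measures, the force term converges to the corresponding term for the limit equation. The effective viscous flux identity is therefore unchanged.

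The remaining steps are the bound on the oscillation defect measure, the renormalization of the limit, and the strong convergence of the density. They use only this identity, the stated bounds and the continuity equation. ∎

For $\varepsilon>0$ and an $\mathbb R^3$-valued map $d$, set

$$w=1-|d|^2,\quad W=\frac{w^2}{4\varepsilon^2},\quad e=\frac{|\nabla d|^2}2+W,\quad h=\Delta d+\frac{wd}{\varepsilon^2}.$$

The Ginzburg–Landau system consists of (1.1), (1.2) and

$$\partial_td+u\cdot\nabla d=h,\qquad F=(\nabla d)^\top h=\operatorname{div}(\nabla d\odot\nabla d-eI).\tag{2.1}$$

**Proposition 3.** *Let $\varepsilon>0$ and $\gamma>N/2$, and assume (1.5). For either boundary condition, the Ginzburg–Landau system has a renormalized weak solution with $|d|\le1$ and $\Delta d\in L^2(Q)$. It satisfies the energy inequality with $e$ in place of $\frac12|\nabla d|^2$. The same holds for the incompressible system.*

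For Dirichlet data this is due to Wang and Yu [WY] when $N=3$ (see also [LLW, §4]), and to Lin and Liu [LL] in the incompressible case. We recall why the construction covers all the stated cases.

Given a smooth Galerkin velocity, the semilinear heat equation in (2.1) has a unique solution $d\in C([0,T];H^1)$ with $\partial_td,\Delta d\in L^2(Q)$. In the Dirichlet case one first subtracts the harmonic extension of the boundary data. The solution depends continuously on $u$, and $|d|\le1$ by the maximum principle. For both boundary conditions,

$$\frac d{dt}\int_\Omega e+\int_\Omega|h|^2=\int_\Omega F\cdot u .$$

The right side cancels the work of the force in the Galerkin momentum equation. So the energy estimate closes in the three-level scheme of [FNP, Fe].

At each level, $F$ is bounded in $L^2L^1$. Since $\varepsilon$ is fixed, $\Delta d$ is bounded in $L^2(Q)$. By the Aubin–Lions lemma, $\nabla d$ converges strongly in $L^2_{\rm loc}$, which identifies the limits in (2.1). The force term is handled as in Lemma 2. At the artificial-viscosity level the test fields are built from $\rho$ itself, which is then bounded in $L^\infty L^p$ for some $p>N$. In the incompressible case only the Galerkin limit is needed.

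## 3. The director

Take solutions from Proposition 3 with $\varepsilon_n\to0$, and index all associated quantities by $n$. Since $|d_0|=1$, they all have initial energy $\mathcal E_0$.

Thus $d_n$ is bounded in $L^\infty H^1$, $\partial_td_n$ in $L^2L^{3/2}$, and $F_n$ in $L^2L^1$. Along a subsequence,

$$d_n\to d\text{ in }C([0,T];L^2),\quad |d|=1,\quad u_n\rightharpoonup u\text{ in }L^2H^1_0,\quad h_n\rightharpoonup h\text{ in }L^2(Q).$$

### The limit equation

Write $u_n\cdot\nabla d_n=\sum_i\partial_i(u_{n,i}d_n)-d_n\operatorname{div}u_n$. Passing to the limit gives $h=\partial_td+u\cdot\nabla d$, and hence $h\cdot d=0$.

We use Chen's device [C]. Test the definition of $h_n$ with $\psi\times d_n$ and pass to the limit. This gives

$$\int_Q\sum_i(d\times\partial_id)\cdot\partial_i\psi=-\int_Q(d\times h)\cdot\psi$$

for bounded $\psi\in L^2H^1$, with zero trace in the Dirichlet case. The choice $\psi=d\times\phi$ gives property 3 of the definition.

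### Elementary estimates

Let $\omega\Subset\Omega$ and $0<\eta<1/2$. For a.e. $t$,

$$-\Delta w_n+2\varepsilon_n^{-2}w_n|d_n|^2=2|\nabla d_n|^2+2d_n\cdot h_n .$$

Test this with a cutoff $\psi\ge0$, and then with $\psi\min(w_n,\eta)$. Using $w_n=w_n|d_n|^2+w_n^2$, we get

$$\int_\omega\frac{w_n}{\varepsilon_n^2}\le C(1+\|h_n(t)\|_2),\qquad \int_{\omega\cap\{w_n<\eta\}}|\nabla w_n|^2\le C\eta(1+\|h_n(t)\|_2).\tag{3.1}$$

Next suppose $\varepsilon_n\|h_n(t)\|_2^2\le1$ and $B_{2\varepsilon_n}(x)\subset\Omega$. The map $y\mapsto d_n(x+\varepsilon_ny,t)$ and its Laplacian are bounded in $L^2(B_2)$. So the map is bounded in $H^2(B_1)\subset C^{1/2}$. Hence, with an absolute constant $c\in(0,\frac12)$,

$$w_n(x,t)\ge\eta\quad\Longrightarrow\quad w_n(\cdot,t)\ge\eta/2\ \text{ on }B_{c\eta^2\varepsilon_n}(x).\tag{3.2}$$

Let $\theta$ be a radial mollifier supported in $B_1$. Define $\zeta\in C_c^\infty(B_1)$ by $\nabla\zeta=-y\theta$, and write $\theta_r=r^{-N}\theta(\cdot/r)$ and $\zeta_r=r^{-N}\zeta(\cdot/r)$. Direct differentiation gives

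$$\partial_r(\theta_r*v)=r\,\zeta_r*\Delta v.\tag{3.3}$$

Integrating (3.3) in $r$ shows that, for $\omega\Subset\omega'\Subset\Omega$ and small $r$,

$$\|\nabla v\|_{L^1(\omega)}\le Cr\|\Delta v\|_{L^1(\omega')}+Cr^{-1}\|v\|_{L^1(\omega')}.$$

By (3.1), $\Delta d_n$ is bounded in $L^1(\omega'\times(0,T))$. Taking $v=d_n-d_{n'}$, we conclude that

$$\nabla d_n\to\nabla d\quad\text{in measure on }Q.\tag{3.4}$$

### A regularity criterion

Sharp [S, Theorem 1.2] proves the following. Suppose $-\Delta v=\Gamma\cdot\nabla v+g$ in a ball, with $\Gamma$ antisymmetric and small in the Morrey space $M^{2,N-2}$. Suppose also $\nabla v\in M^{2,N-2}$ and $g\in L^p$, where $N/2<p<N$. Then $\nabla v\in L^{2p/(N-p)}_{\rm loc}$.

For sphere-valued $v$, take $\Gamma^{ij}=v^i\nabla v^j-v^j\nabla v^i$ and $p=2N/3$. This gives $\nabla v\in L^4_{\rm loc}$, and hence the next lemma.

**Lemma 4.** *There is $\varepsilon_*>0$ with the following property. Let $B$ be a ball and $v\in H^1(B;S^2)$, with $\Delta v+|\nabla v|^2v\in L^2(B)$. Suppose $r^{2-N}\int_{B\cap B_r(y)}|\nabla v|^2\le\varepsilon_*$ for all $y\in B$ and $r>0$. Then $v\in H^2_{\rm loc}(B)$.*

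It remains to identify the limit of $F_n$.

## 4. The force in two dimensions

**Proposition 5.** *If $N=2$, then $\mathbb T_n:=\nabla d_n\odot\nabla d_n-e_nI\to\mathbb T(d)$ in $\mathcal D'(Q)$.*

*Proof. The trace.* We have $\operatorname{tr}\mathbb T_n=-2W_n$. Fix $\omega\Subset\Omega$ and $\Lambda\ge1$. We claim that $\int_\omega W_n(t_n)\to0$ for any times $t_n$, outside a null set, with $\|h_n(t_n)\|_2^2\le\Lambda$.

Along a subsequence, $\mathbb T_n(t_n)$ and $W_n(t_n)$ converge to measures $\overline{\mathbb T}$ and $\overline W$. Since $F_n(t_n)$ is bounded in $L^1$, $\operatorname{div}\overline{\mathbb T}$ is a finite measure. Test it with $(y-x)\psi((y-x)/r)$, where $\psi\in C_c^\infty$ and $\psi(0)=1$, and let $r\to0$. This gives $\operatorname{tr}\overline{\mathbb T}(\{x\})=0$. So $\overline W$ has no atoms in $\Omega$.

By (3.2), each point of $\omega\cap\{w_n\ge\eta\}$ is the centre of a ball of radius $c\eta^2\varepsilon_n$ carrying energy at least $c'\eta^6$. This set is therefore covered by at most $C\eta^{-6}$ balls of radius $\varepsilon_n$. Along a subsequence their centres converge. Since $\overline W$ has no atoms, the integral of $W_n(t_n)$ over these balls tends to zero.

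On the rest of $\omega$, (3.1) gives $\int W_n(t_n)\le C\eta\sqrt\Lambda$. Letting $\eta\to0$ proves the claim.

The times with $\|h_n(t)\|_2^2>\Lambda$ have measure at most $C/\Lambda$. Hence $W_n\to0$ in $L^1(\omega\times(0,T))$.

*The trace-free part.* It is encoded by the Hopf differential

$$H_n=\tfrac12(|\partial_1d_n|^2-|\partial_2d_n|^2)-i\,\partial_1d_n\cdot\partial_2d_n .$$

The identity $\operatorname{div}\mathbb T_n=F_n$ reads $\bar\partial H_n=\partial W_n+\frac12(F_{n,1}-iF_{n,2})$. For $\psi\in C_c^\infty(\Omega)$ it follows that

$$\psi H_n=\mathcal S(\psi W_n)+\mathcal Cg_n .$$

Here $\mathcal S$ and $\mathcal C$ are the Beurling and Cauchy transforms. The function $g_n$ is supported in $\operatorname{supp}\psi$ and bounded in $L^2L^1$.

The first term tends to zero in measure, because $\mathcal S$ is of weak type $(1,1)$. It also tends to zero in distributions, because $\mathcal S$ maps test functions to bounded functions.

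By (3.4), $\mathcal Cg_n$ then converges in measure to $\psi H$, where $H$ is the Hopf differential of $d$. By Young's inequality $\mathcal Cg_n$ is bounded in $L^{3/2}(Q)$, so it converges in $L^1(Q)$. Thus $H_n\to H$ in $\mathcal D'(Q)$. ∎

## 5. The force in three dimensions

**Theorem 6.** *Let $N=3$. Suppose that $\rho_n$ is bounded in $L^\infty L^\gamma\cap L^{2q}(Q)$, where*

$$1\le q\le\tfrac32<\gamma,\qquad \gamma+3q>6.\tag{5.1}$$

*Then $F_n\to(\nabla d)^\top h$ in $\mathcal D'(Q)$.*

The proof tests the momentum equation only with divergence-free fields. It therefore also covers the incompressible system, with $\rho_n\equiv1$, $q=3/2$ and $\gamma=2$.

**Conventions.** In this section we drop the index $n$ and call the limits $d_\infty,h_\infty$. The functions $\rho,u,h,e,F,\nabla d$ are extended by zero outside $Q$.

Fix a smooth vector field $\varphi$ supported in $\omega\times J$, where $\omega\Subset\Omega$ and $J\Subset(0,T)$. Fix $\delta\in(0,1)$ and set $\Lambda=1/\delta$.

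Parameters $\kappa,b,m$ will be determined by $\delta$. We then choose $m',M,k_0,r_0$, in this order, and finally let $n\to\infty$. Constants $C$ are independent of all these parameters. Constants $C_\delta$ may depend on $\delta,\kappa,b,m$, but not on $m',M,k_0,r_0,n$.

For a base point $z=(x,t)$, write

$$\|g\|_{p,r}=\Big(\frac1{|B_r|}\int_{B_r(x)}|g|^p\Big)^{1/p},\qquad I_s=(t-s,t+s).$$

Let $\langle g\rangle_{r,s}$ denote the average of $g$ over $B_r(x)\times I_s$. Set

$$d\sigma=e\,dx\,dt,\qquad E=\{|\nabla d-\nabla d_\infty|>1\}\subset Q .$$

Then $\sigma(Q)\le C$, and $|E|\to0$ by (3.4). Also

$$F-(\nabla d_\infty)^\top h-F1_E=1_{Q\setminus E}(\nabla d-\nabla d_\infty)^\top h-1_E(\nabla d_\infty)^\top h\to0\quad\text{in }L^1(Q).$$

Since $h\rightharpoonup h_\infty$ in $L^2$, it suffices to prove

$$\int_EF\cdot\varphi\to0.\tag{5.2}$$

### Step 1. Monotonicity and good times

We use a version of the almost-monotonicity formula of [LW]. Fix $t$ and let $\Theta(r)=r^{-1}\int_{B_r(x)}e$. Test $F=\operatorname{div}(\nabla d\odot\nabla d-eI)$ with $y-x$ on $B_r(x)\Subset\Omega$. This gives

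$$r^2\Theta'(r)=r\int_{\partial B_r}|\partial_rd|^2+2\int_{B_r}W-\int_{B_r}F\cdot(y-x)\ge-r\|h(t)\|_2\sqrt{2r\Theta(r)} .$$

So $\sqrt{\Theta(r)}+\sqrt{2r}\,\|h(t)\|_2$ is nondecreasing. Consequently

$$\Theta(r)\le2\Theta(R)+4R\|h(t)\|_2^2\qquad(r\le R,\ B_R(x)\Subset\Omega).\tag{5.3}$$

Let $J'$ be the set of $t\in J$ at which $\|h(\cdot)\|_2^2$ and its Hardy–Littlewood maximal function in time are both at most $\Lambda$. Null sets of times are discarded throughout. The maximal theorem gives $|J\setminus J'|\le C\delta$.

Put $S=\omega\times J'$. By (5.3) and the energy bound, for $(x,t)\in S$ and all $r,s>0$,

$$\int_{B_r(x)}e(\cdot,t)\le C\Lambda r,\qquad \sigma(B_r(x)\times I_s)\le C\Lambda rs.\tag{5.4}$$

The first bound also holds, after doubling $r$, for the intersection of $\omega$ with a ball centred anywhere.

### Step 2. Energy concentrates only where the director oscillates

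For $\kappa\in(0,1)$ and $r_0<\operatorname{dist}(\omega,\partial\Omega)$, define

$$\operatorname{osc}(x,t,r)=\min_{|p|\le1}\|d(\cdot,t)-p\|_{1,r},\qquad A=\{z\in S:\operatorname{osc}(z,r)>\kappa\text{ for some }r\le r_0\}.$$

We claim that $\kappa$ can be chosen, depending on $\delta$ but not on $r_0$, so that

$$\limsup_{n\to\infty}\int_{(S\setminus A)\cap E}|\nabla d|^2\le\delta.\tag{5.5}$$

This is a no-neck estimate in the spirit of Lin–Rivière [LR]. The proof combines the div–curl argument of [CLMS] with Hedberg's optimization of the radius [He].

*The modulus.* Fix $\eta\in(0,\frac12)$. Suppose that $z\in S$ and $w(z)\ge\eta$, with $n$ large. By (3.2), $w\ge\eta/2$ on $B_{c\eta^2\varepsilon}(x)$.

By (5.4), $\|w\|_{2,L\varepsilon}^2\le C\Lambda L^{-2}$. So for a large $L=L(\eta,\Lambda)$, we have $w\le\eta/4$ on at least half of $B_{L\varepsilon}(x)$.

The values of $d$ on these two sets are at distance at least $\eta/8$. Therefore $\operatorname{osc}(z,L\varepsilon)\ge c'\eta(\eta^2/L)^3$. Taking $\kappa$ smaller than this number, we get

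$$w<\eta\quad\text{on }S\setminus A\quad\text{for large }n.$$

*The angular part.* Let $j_i=d\times\partial_id$. For every constant vector $p$,

$$\sum_i\partial_ij_i=d\times h,\qquad \partial_kj_i-\partial_ij_k=\partial_k\big((d-p)\times\partial_id\big)-\partial_i\big((d-p)\times\partial_kd\big).$$

Insert these in $\Delta j_i=\partial_i\sum_k\partial_kj_k+\sum_k\partial_k(\partial_kj_i-\partial_ij_k)$. Take $p$ to be the mean of $d$ on $B_r(x)$. By (3.3) and the Sobolev–Poincaré inequality,

$$|\partial_r(\theta_r*j)(x)|\le C\|h\|_{1,r}+\frac Cr\|d-p\|_{3,r}\|\nabla d\|_{3/2,r}\le Cg(x,t),$$

where

$$g=\mathcal Mh+\big(\mathcal M|\nabla d|^{3/2}\big)^{4/3}$$

and $\mathcal M$ is the spatial maximal operator. Since $\mathcal M$ is bounded on $L^2$ and $L^{4/3}$, we have $\int_Qg\le C$.

Now let $z\in S\setminus A$ and $r\le r_0$, and let $p$ attain $\operatorname{osc}(z,r)$. Write $j_i=(d-p)\times\partial_id+p\times\partial_i(d-p)$. Using $\|d-p\|_{2,r}^2\le2\kappa$ and (5.4), we get $|\theta_r*j(x)|\le C\sqrt{\kappa\Lambda}/r$. Thus, for a.e. such $z$,

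$$|j(z)|\le C\big(\sqrt{\kappa\Lambda}/r+r\,g(z)\big)\quad\text{for all }r\le r_0 .$$

Optimizing in $r$ gives $|j|^2\le C\sqrt{\kappa\Lambda}\,g+C\kappa\Lambda r_0^{-2}$.

On $S\setminus A$ we have $\frac12|\nabla d|^2\le|d|^2|\nabla d|^2=|j|^2+\frac14|\nabla w|^2$. By (3.1) and $|E|\to0$, the left side of (5.5) is at most $C(\sqrt{\kappa\Lambda}+\eta)$. Choosing first $\eta$ and then $\kappa$ proves (5.5).

### Step 3. Estimates at typical points

By (5.1), $\tau:=(\frac32-q)/(\gamma-q)$ lies in $[0,\frac14)$. Fix a positive integer $\ell$ such that $\alpha=1/(2\ell)$ satisfies $14\alpha\le1-4\tau$. Define

$$R_k=2^{-\ell k},\qquad s_k=R_k^{1+2\alpha}=2^{-(\ell+1)k},\qquad v_k=R_ks_k .$$

From now on, $k_0$ is large enough that $B_{2R_k}(x)\times I_{s_k}\Subset Q$ for all $k\ge k_0$ and $z\in S$.

Let $G=|h|^2+|u|^2+|\nabla u|^2+\rho^{2q}$, so that $\int G\le C$. Fubini's theorem and the first bound in (5.4) give $\int_S\langle G\rangle_{r,s}\,d\sigma\le C\Lambda r^{-2}$. Hence

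$$\int_S\ \sum_{r,s\in\{1,1/2,1/4,\dots\}}(rs)^{\alpha/2}\,r^2\langle G\rangle_{r,s}\,d\sigma\le C\Lambda .$$

By Chebyshev's inequality there is $S'\subset S$, with $\sigma(S\setminus S')\le\delta$, on which

$$\langle G\rangle_{r,s}^{1/2}\le C_\delta\,r^{-1}(rs)^{-\alpha/4}\qquad(0<r,s\le1).$$

The Sobolev–Poincaré inequality and telescoping of averages give

$$\|u\|_{6,r}\le C\|u\|_{2,1}+C\sum_{i\ge0,\ 2^ir\le1}2^ir\,\|\nabla u\|_{2,2^ir}.$$

Take the $L^2$ average over $I_s$ and sum the geometric series. For $z\in S'$ and $r^3\le s\le1$ we obtain

$$\langle G\rangle_{r,s}^{1/2}\le C_\delta r^{-1-\alpha},\qquad \Big(\frac1s\int_{I_s}\|u\|_{6,r}^2\,dt'\Big)^{1/2}\le C_\delta r^{-\alpha}.\tag{5.6}$$

We draw two consequences for $z\in S'$.

*The director changes slowly.* Use $\partial_td=h-u\cdot\nabla d$ with (5.4) and (5.6). If $r^3\le s\le1$ and $B_r(x)\times I_s\subset Q$, then

$$\|d(t')-d(t)\|_{1,r}\le C_\delta\,s\,r^{-1-\alpha}\qquad(t'\in I_s).\tag{5.7}$$

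*The density is controlled at all nearby times.* Since $\rho\in L^{2q}(Q)$, truncation in the renormalized equation gives

$$\partial_t\rho^q+\operatorname{div}(\rho^qu)=(1-q)\rho^q\operatorname{div}u .$$

Let $r=R_k$ and $s=s_k$, with $k\ge k_0$. Let $\psi$ be a standard cutoff for $B_r(x)$ in $B_{2r}(x)$, and put $y(t')=r^{-3}\int\rho^q\psi$. By (5.6),

$$\frac1s\int_{I_s}y\le C_\delta r^{-1-\alpha},\qquad \int_{I_s}|y'|\le Cs\big\langle\rho^q(|\nabla u|+|u|/r)\big\rangle_{2r,s}\le C_\delta\,s\,r^{-2-2\alpha}=C_\delta r^{-1}.$$

So $\|\rho(t')\|_{q,r}^q\le C_\delta r^{-1-\alpha}$ for a.e. $t'\in I_s$. Also $\|\rho(t')\|_{\gamma,r}^\gamma\le Cr^{-3}$. Since $\frac32=(1-\tau)q+\tau\gamma$, Hölder's inequality and the choice of $\alpha$ give

$$\operatorname*{ess\,sup}_{t'\in I_{s_k}}\|\rho(t')\|_{3/2,R_k}\le C_\delta R_k^{-\frac23(1+2\tau+\alpha)}\le C_\delta R_k^{-1+4\alpha}.\tag{5.8}$$

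### Step 4. Divergence-free test fields that detect concentration

Fix a radial $\psi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. For $0<b<\frac12$, define

$$\Psi(y)=\psi(y)\,(b^2+|y|^2)^{1/4},\qquad K=(\Delta\Psi)I-\nabla^2\Psi .$$

The matrix $K$ is smooth, symmetric and supported in $B_1$. Its columns are divergence free.

Write $X=b^2+|y|^2$. On $B_{1/2}$, the eigenvalues of $\nabla^2\Psi$ are $\frac12X^{-3/4}$, twice, and

$$\tfrac12X^{-3/4}-\tfrac34|y|^2X^{-7/4}\ge-\tfrac14X^{-3/4}.$$

Each eigenvalue of $K$ is a sum of two of these three numbers. So $K\ge\frac14X^{-3/4}I$ on $B_{1/2}$. Outside $B_{1/2}$, $K$ is bounded independently of $b$. Thus

$$K\ge\big(\tfrac18b^{-3/2}1_{B_b}-C1_{B_1}\big)I.\tag{5.9}$$

Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\int\chi=1$. Define

$$\Phi_{k,z}(y,t')=K\Big(\frac{y-x}{R_k}\Big)\chi\Big(\frac{t'-t}{s_k}\Big),\qquad Z=A\cap S' .$$

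**Claim.** *There is $b=b(\delta)$ with the following property. Given $M$ and $k_0$, if $r_0$ is small enough, then every $z\in Z$ has at least $M$ indices $k\ge k_0$ with*

$$\int\Phi_{k,z}\,d\sigma\ge v_kI.\tag{5.10}$$

To prove it, choose $r\le r_0$ with $\operatorname{osc}(z,r)>\kappa$. Consider the indices $k$ with

$$r/b\le R_k\le r^{(1+3\alpha/2)/(1+2\alpha)} .$$

The exponent on the right lies in $(0,1)$. So if $r_0$ is small, there are at least $M$ such indices, and all of them exceed $k_0$.

For these indices $r^3\le s_k\le r^{1+3\alpha/2}$. By (5.7), if $r_0$ is small,

$$\operatorname{osc}(x,t',r)\ge\kappa-C_\delta r^{\alpha/2}\ge\kappa/2\qquad(t'\in I_{s_k}).$$

Poincaré's inequality gives $r^{-1}\int_{B_r(x)}e(\cdot,t')\ge2c\kappa^2$, with $c>0$ absolute. Then (5.3) gives

$$\int_{B_{bR_k}(x)}e(\cdot,t')\ge bR_k\big(c\kappa^2-2R_k\|h(t')\|_2^2\big).$$

Integrate against the time cutoff, and use $t\in J'$, (5.9) and (5.4). We find

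$$\int\Phi_{k,z}\,d\sigma\ge v_k\Big(\tfrac18b^{-1/2}\big(c\kappa^2-4\Lambda R_k\big)-C\Lambda\Big)I .$$

Choose $b$ with $\frac1{16}c\kappa^2b^{-1/2}\ge C\Lambda+1$. For small $r_0$ we also have $4\Lambda R_k\le c\kappa^2/2$. This proves the claim.

### Step 5. The force is small at most scales

Test (1.2) with the columns of $\Phi=\Phi_{k,z}$. The pressure and bulk viscosity terms vanish, so

$$\int\Phi F=\int(\partial_t\Phi)\rho u+\sum_i\int\rho u_i(\partial_i\Phi)u-\mu\sum_i\int(\partial_i\Phi)\partial_iu .$$

Let $z\in S'$ and $k\ge k_0$. By (5.6), (5.8) and Hölder's inequality, the first two terms, divided by $v_k$, are bounded by

$$C_\delta\frac{R_k^2}{s_k}\langle\rho|u|\rangle_{R_k,s_k}+C_\delta R_k\langle\rho|u|^2\rangle_{R_k,s_k}\le C_\delta\big(R_k^\alpha+R_k^{2\alpha}\big).$$

Set $V_k(z)=v_k^{-1}\sum_i\int(\partial_i\Phi_{k,z})\partial_iu$. Then

$$v_k^{-1}\Big|\int\Phi_{k,z}F\Big|\le C_\delta R_k^\alpha+\mu|V_k(z)|.\tag{5.11}$$

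The viscous terms are square summable over the scales:

$$\sum_{k\ge0}\int_S|V_k|^2\,d\sigma\le C_\delta.\tag{5.12}$$

To see this, write $V_k(x,t)=s_k^{-1}\int\chi\big(\frac{t'-t}{s_k}\big)U_k(x,t')\,dt'$, where

$$U_k(x,t')=R_k^{-2}\sum_i\int(\partial_iK)\Big(\frac{y-x}{R_k}\Big)\partial_iu(y,t')\,dy .$$

Partition space into cubes of side $R_k$. On each cube use (5.4) and the embedding $H^2\subset L^\infty$. For $t\in J'$, Plancherel's theorem then gives

$$\begin{aligned}\int_\omega|U_k(x,t')|^2e(x,t)\,dx&\le C\Lambda R_k^{-2}\sum_{i=0}^2R_k^{2i}\|\nabla^iU_k(t')\|_2^2\\ &\le C\Lambda\int|R_k\xi|^2(1+|R_k\xi|)^4|\widehat K(R_k\xi)|^2\,|\widehat{\nabla u}(\xi,t')|^2\,d\xi .\end{aligned}$$

Since $\widehat K$ is a Schwartz function, the sum over $k$ of the multipliers is bounded by $C_\delta$. Jensen's inequality in $t'$, integration in $t$, and the bound on $\|\nabla u\|_{L^2(Q)}$ give (5.12).

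### Step 6. A stopping-time argument

Write $F=fe$, with $f=0$ where $e=0$. Since $|F|^2\le2e|h|^2$, we have $\|f\|_{L^2(\sigma)}\le C$. For $z\in Z$, let $\mathcal K(z)$ consist of the first $M$ indices $k\ge k_0$ satisfying (5.10).

We use a randomly shifted lattice, as in [NTV]. Partition $\mathbb R^3\times\mathbb R$ into the standard translates of $[0,R_k)^3\times[0,s_k)$. Shift all these nested partitions by one vector, uniformly distributed in $[0,1)^4$. Let $P_k(z)$ be the cell of generation $k$ containing $z$.

For an integer $m\ge1$, and $k_0\ge m$, call $k\in\mathcal K(z)$ *admissible* if $\operatorname{supp}\Phi_{k,z}\subset P_{k-m}(z)$. Each index fails to be admissible with probability at most $8\cdot2^{-m}$. So more than half of the indices fail with probability at most $16\cdot2^{-m}$.

Choose $m=m(\delta)$ with $16\cdot2^{-m}\sigma(Q)\le\delta$ for all $n$. By Fubini's theorem we can fix a shift, depending on $n$, with this property: every $z\in Z$ outside a set of $\sigma$-measure at most $\delta$ has at least $M/2$ admissible indices.

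Let $\mathbb E_k$ denote $\sigma$-averaging over the cells of generation $k$. Put

$$f_k=\mathbb E_kf,\qquad f^*=\sup_k\mathbb E_k|f|,\qquad D_k=\mathbb E_{k-m}|f_{k+m'}-f_{k-m}| .$$

Doob's inequality and the orthogonality of martingale differences give

$$\|f^*\|_{L^2(\sigma)}\le C,\qquad \sum_{k\ge m}\|D_k\|_{L^2(\sigma)}^2\le C(m+m').\tag{5.13}$$

Let $k$ be admissible for $z$, and write $\Phi=\Phi_{k,z}$ and $P=P_{k-m}(z)$. Since $f_{k-m}$ is constant on $P$,

$$\Big(\int\Phi\,d\sigma\Big)f_{k-m}(z)=\int\Phi F-\int_P\Phi\,(f_{k+m'}-f_{k-m})\,d\sigma-\int_P(\Phi-\mathbb E_{k+m'}\Phi)f\,d\sigma .$$

We have $|\Phi-\mathbb E_{k+m'}\Phi|\le C_\delta2^{-m'}$, and $\sigma(P)\le C_\delta v_k$ by (5.4). So (5.10) and (5.11) imply

$$|f_{k-m}(z)|\le C_\delta\big(R_{k_0}^\alpha+2^{-m'}f^*(z)+|V_k(z)|+D_k(z)\big).$$

If $z$ has at least $M/2$ admissible indices, then one of them satisfies $|f_{k-m}(z)|\le Y(z)$, where

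$$Y=C_\delta\Big(R_{k_0}^\alpha+2^{-m'}f^*+M^{-1/2}\Big[\sum_{k\ge k_0}\big(|V_k|^2+D_k^2\big)\Big]^{1/2}\Big).$$

By (5.12) and (5.13),

$$\int_ZY^2\,d\sigma\le C_\delta\Big(R_{k_0}^{2\alpha}+4^{-m'}+\frac{m+m'}M\Big).$$

Choose $m'$ and then $M$ so that this is at most $\delta^3$ for all sufficiently large $k_0$. For each such $k_0$, choose $r_0$ as in Step 4. Then $\sigma(Z\cap\{Y>\delta\})\le\delta$.

For an admissible index, (5.10) also gives $v_k\le\|K\|_\infty\sigma(P)$, while $|P|\le C_\delta R_k^2v_k$.

We have now discarded three sets, each of $\sigma$-measure at most $\delta$. Every remaining point of $A$ lies in a cell $P$, of generation at least $k_0-m$, such that

$$\Big|\int_PF\Big|\le\delta\,\sigma(P),\qquad |P|\le C_\delta R_{k_0}^2\,\sigma(P).$$

The maximal cells with these properties are disjoint. Let $O$ be their union. Each has diameter at most $C_\delta R_{k_0}$. Summing over these cells, and replacing $\varphi$ by a constant on each, we obtain

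$$\sigma(A\setminus O)\le3\delta,\qquad |O|\le C_\delta R_{k_0}^2,\qquad \Big|\int_OF\cdot\varphi\Big|\le C\delta+C_\delta R_{k_0}.\tag{5.14}$$

### Step 7. Conclusion

Decompose

$$\int_EF\cdot\varphi=\int_OF\cdot\varphi-\int_{O\setminus E}F\cdot\varphi+\int_{E\setminus O}F\cdot\varphi .$$

The first term is controlled by (5.14).

On $O\setminus E$ we have $|F|\le(1+|\nabla d_\infty|)|h|$. So the second term is at most $C\|1+|\nabla d_\infty|\|_{L^2(O\cap Q)}$. By (5.14) this tends to zero as $k_0\to\infty$, uniformly in $n$.

For the third term, cover $(\omega\times J)\cap(E\setminus O)$ by the three sets

$$\omega\times(J\setminus J'),\qquad (S\setminus A)\cap E,\qquad A\setminus O .$$

By Step 1, (5.5) and (5.14), the integral of $|\nabla d|^2$ over their union is at most $C\delta+o(1)$. By the Cauchy–Schwarz inequality, the third term is at most $C\sqrt\delta+o(1)$.

Let $n\to\infty$ and then $k_0\to\infty$. This gives $\limsup_n|\int_EF\cdot\varphi|\le C\sqrt\delta$, with $C$ independent of $\delta$. Hence (5.2) holds, and Theorem 6 is proved. ∎

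## 6. Proof of Theorem 1

Take the sequence from Section 3. Its limit satisfies property 3 of the definition. The initial value of $d$, and its boundary value in the Dirichlet case, pass to the limit.

**The force for $N=2$.** The smallness condition in Lemma 4 holds on all sufficiently small balls. So $d(t)\in H^2_{\rm loc}(\Omega)$ for a.e. $t$, and (1.4) holds. Proposition 5 gives

$$F_n\to\operatorname{div}\mathbb T(d)=(\nabla d)^\top\Delta d .$$

**The force for $N=3$.** If $\gamma\ge3$, take $q=3/2$ in Theorem 6. If $15/7<\gamma<3$, Lemma 2(i) bounds $\rho_n$ in $L^p(Q)$ for every $p<5\gamma/3-1$. Choose $q$ with

$$2-\frac\gamma3<q<\min\Big\{\frac32,\ \frac{5\gamma}6-\frac12\Big\}.$$

This is possible because $\gamma>15/7$, and then the hypotheses of Theorem 6 hold. So $F_n\to(\nabla d)^\top h=(\nabla d)^\top\Delta d$. The same conclusion holds in the incompressible case.

**The fluid equations.** In cases (a) and (b), Lemma 2(ii) now gives properties 1, 2 and 4. In case (c), the Aubin–Lions lemma gives $u_n\to u$ in $L^2(Q)$, and the bound on $\partial_tu_n$ also gives convergence in $C_wL^2$. This suffices to pass to the limit. Property 5 follows from weak lower semicontinuity and $W_n\ge0$.

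**The singular set for $N=3$.** By Fatou's lemma, for a.e. $t$ there is a subsequence along which $\|h_n(t)\|_2^2\le L<\infty$. We may assume that $e_n(t)\,dx$ converges to a measure $\mathfrak m$ with $\mathfrak m(\Omega)\le\mathcal E_0$. Put $\varepsilon_{**}=\varepsilon_*/20$.

Suppose $\liminf_{R\to0}\mathfrak m(B_R(x))/R<\varepsilon_{**}$. Choose a small $R$ with $\mathfrak m(B_{3R}(x))<3R\varepsilon_{**}$ and $RL<\varepsilon_{**}$. By (5.3) and lower semicontinuity,

$$r^{-1}\int_{B_r(y)}|\nabla d(t)|^2\le20\varepsilon_{**}=\varepsilon_*\qquad(y\in B_R(x),\ r\le R).$$

By Lemma 4, $d(t)$ is $H^2$ near $x$.

Let $\Sigma_t$ be the relatively closed set of points near which $d(t)$ is not $H^2$. At each of its points, $\liminf_{R\to0}\mathfrak m(B_R(x))/R\ge\varepsilon_{**}$. The Vitali covering lemma gives $\mathcal H^1(\Sigma_t)\le C\mathcal E_0$. ∎
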